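\documentclass[11pt]{article}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\Dc}{{\mathcal D}}
\newcommand{\Db}{{\mathcal D}_b}
\newcommand{\Fc}{{\mathcal F}}
\newcommand{\Gc}{{\mathcal G}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Oc}{{\mathcal O}}
\newcommand{\fR}{{\mathfrak R}}
\newcommand{\head}[1]{\vspace*{2mm}\noindent\textbf{#1:}\ }
\newcommand{\prf}[1]{\vspace*{2mm}\noindent\textit{#1:}\ }
\newcommand{\eop}{\hfill$\square$\vspace*{2mm}}

\begin{document}

\title{The local algebras of energy bounded quantum fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\noindent {\bf Abstract.} Wightman fields obeying polynomial energy bounds,
of any order and in any number of spacetime dimensions, are shown to generate
a Haag-Kastler net. No further positivity or selfadjointness condition is
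needed. The result holds for all bounds of the form $\exp(H^\gamma)$ with
$\gamma < 1/2$, and its proof uses no symmetry other than the time
translations. In this generality the exponent is optimal: a central commutator
attached to linked supports gives rise to a local, translation covariant field
with $\gamma = 1/2$ whose von Neumann algebras violate locality. \\[2mm]
{\bf Mathematics Subject Classification.} \ 81T05, 47L60, 47B25 \\[2mm]
{\bf Keywords.} \ Wightman fields, Haag-Kastler axioms, energy bounds,
strong commutativity, central commutators
}

\section{Introduction}

The passage from quantum fields to local algebras of bounded operators is an
old problem of relativistic quantum field theory. In the Wightman framework
\cite{StWi}, spacelike separated fields commute on a dense domain. The axioms
of Haag and Kastler \cite{HaKa} require that their bounded functions commute,
and Nelson's example \cite{Ne} shows that for unbounded operators the first
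property does not imply the second. The gap was closed by Borchers and
Zimmermann for fields which have the vacuum as an analytic vector \cite{BoZi},
and by Driessler and Fr\"ohlich for fields which obey linear energy bounds
\cite{DrFr}. Fields of high dimension can only be expected to obey polynomial
bounds, however \cite{FrHe}. For such fields, and for those bounded by
$\exp(H^\gamma)$ with $\gamma < 1$, the existence of a local net was reduced
to further conditions. These are the locality of the algebras generated by a
single smeared field \cite{DrSuWi} or additional positivity properties of the
Wightman functions \cite{BoYn,Bu}, cf.\ the review \cite{BuHa}. To our
knowledge it has remained open whether polynomial bounds suffice by
themselves. The question has also been raised in chiral conformal field theory
\cite{CaKaLoWe}, cf.\ \cite{RaTaTe}; there it was answered for a class of
fields that can be bounded locally by the stress tensor \cite{CaTaWe}.

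We show here that polynomial bounds do suffice, as do all bounds with exponent
$\gamma < 1/2$. We also show that, for translation covariant fields, the
statement fails at $\gamma = 1/2$.

Our counterexample draws on an observation of Buchholz, Ciolli, Ruzzi and
Vasselli \cite{BCRV}. They proved that the commutator of two intrinsic vector
potentials of the electromagnetic field with spacelike separated supports does
not change under small translations of either support. It is therefore
central, although it need not vanish if the supports are linked. They built
this fact into the group commutators of a universal C*-algebra. A similar
stability of commutation relations under small
translations is the only aspect of locality that enters into our existence
proof. It allows us to average a field in time, which makes the resolvent of
its averaged square controllable. A non-vanishing central commutator of linked
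supports, on the other hand, is what produces the counterexample. Its value is
tuned to $2\pi i$, so that it disappears from the field algebra but remains
visible to bounded functions of the field.

Let us fix the setting. We consider any family of tempered fields $\Phi$ on
Minkowski space $\RR^d$, $d \geq 2$, which is stable under taking adjoints.
The fields act on the usual dense domain $\Dc \subset \Hc$, obtained by
smearing the vectors $\Phi_1(x_1) \cdots \Phi_n(x_n) \Omega$ with Schwartz
functions, where $\Omega$ is the vacuum. They commute on $\Dc$ at spacelike
distances and are covariant under a unitary representation of the translations
which fixes $\Omega$ and satisfies the spectrum condition. Lorentz covariance
is not assumed. The time translations are $U(t) = e^{itH}$, and $P_E$ is the
spectral projection of $H$ for the interval $[0,E]$. The space of vectors of
bounded energy is denoted by $\Db \doteq \bigcup_E P_E \Hc$.

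\head{Definition}
The fields obey energy bounds with exponent $\gamma > 0$ if for each field
$\Phi$ and each test function $f$ with compact support there is a constant $C$
such that
\begin{equation} \label{bound}
\| \Phi(f) \varphi \| \leq C \, \| e^{H^\gamma} \varphi \| \, ,
\quad \varphi \in \Dc \cap \Db \, .
\end{equation}

\vspace*{1mm}
Polynomial bounds, where $(1+H)^k$ appears on the right hand side with
arbitrary $k$, imply \eqref{bound} for every $\gamma > 0$.

Given a closable operator $A$, let $\fR(A)$ be the smallest von Neumann
algebra with which its closure $\overline{A}$ is affiliated. Its commutant
consists of the bounded operators $T$ for which
$T \overline{A} \subset \overline{A} T$ and
$T^* \overline{A} \subset \overline{A} T^*$. For an open region
$\Oc \subset \RR^d$, let $\fR(\Oc)$ be generated by the algebras
$\fR(\Phi(f))$, where $f$ has compact support in $\Oc$. The problem is to
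decide whether the net $\Oc \mapsto \fR(\Oc)$ is local.

The next section contains the proof of locality for $\gamma < 1/2$. The third
section deals with central commutators. It gives the counterexample and an
application to the algebra of \cite{BCRV}. A summary follows, and two
auxiliary facts about smoothing in time are proved in the appendix.

\section{The local algebras}

The main result of this article is the following statement.

\head{Theorem}
Let the fields obey energy bounds with some exponent $\gamma < 1/2$. Then
$\fR(\Oc_1)$ and $\fR(\Oc_2)$ commute whenever $\Oc_1$ and $\Oc_2$ are
spacelike separated. The net $\Oc \mapsto \fR(\Oc)$ is isotonous and covariant
under the spacetime symmetries of the fields, and $\Omega$ is cyclic for the
algebra which it generates.

\vspace*{2mm}
We derive it from a criterion which refers only to a Hilbert space $\Hc$ and a
selfadjoint operator $H \geq 0$. Fix $0 < \gamma < 1/2$ and put
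$$
G \doteq e^{H^\gamma} \, , \qquad \Gc \doteq \bigcap_{n \in \NN} D(G^n) \, .
$$
An operator $A : \Db \to \Hc$ is called \emph{tame} if there is an operator
$A^\dagger : \Db \to \Hc$ with
$\langle A^\dagger \psi, \varphi \rangle = \langle \psi, A \varphi \rangle$ on
$\Db$, and if $A G^{-1}$ and $A^\dagger G^{-1}$ are bounded. Such an operator
is closable, and $D(G) \subset D(\overline{A})$. Bounded operators are tame.
We write $A(t) \doteq U(t) A U(-t)$. Two tame operators $A, B$ are said to
\emph{commute weakly} if
$$
\langle A^\dagger \psi, B \varphi \rangle =
\langle B^\dagger \psi, A \varphi \rangle \, , \quad \psi, \varphi \in \Db \, .
$$
This holds if and only if $A^\dagger$ and $B^\dagger$ commute weakly.

\head{Proposition}
Let $A, B$ be tame, and let $A(t)$ commute weakly with $B$ and with
$B^\dagger$ for all sufficiently small $|t|$. Then $\fR(A)$ and $\fR(B)$
commute.

\vspace*{2mm}
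The proof requires some preparation. Let $h$ be the multiple of
$\exp(-1/(1-t^2))$ on $(-1,1)$, extended by zero, which has integral $1$. For
$\eta > 0$ put $h_\eta(t) \doteq \eta^{-1} h(t/\eta)$ and
$A_\eta \doteq \int \! dt \, h_\eta(t) A(t)$. If $A$ is tame, then
$A_\eta \varphi \to A \varphi$ for $\varphi \in \Db$ as $\eta \to 0$. The
following facts are established in the appendix. The second one is essentially
contained in \cite{FrHe,DrSuWi}.

\head{Smoothing Lemma}
Let $A$ be tame.
\begin{itemize}
\item[(i)] $A_\eta$ extends to an operator mapping $\Gc$ into itself, and
$G^n A_\eta G^{-n-1}$ is bounded for all $n \geq 0$. The same holds for its
adjoint $(A^\dagger)_\eta$.
\item[(ii)] If a bounded operator $T$ commutes weakly with $A(s)$ for all
sufficiently small $|s|$, then $T \overline{A} \subset \overline{A} T$.
\end{itemize}

Now fix $\eta$ and put $a \doteq A_\eta$. We would like to approximate $a$ by
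the bounded operators $a (1 + \varepsilon a^\dagger a)^{-1}$. But
$a^\dagger a$ need not be essentially selfadjoint, and nothing is known about
the energy transferred by its resolvents. Both difficulties disappear if one
averages over time with the probability density
$$
k(t) \doteq \frac{\lambda}{\pi \cosh(\lambda t)} \, , \quad \lambda \geq 1 \, .
$$
So we define on $\Gc$ the operators
$$
N \doteq \int \! dt \, k(t) \, a(t)^\dagger a(t) \, , \qquad
M \doteq \int \! dt \, k(t) \, a(t) \, ,
$$
suppressing their dependence on $\lambda$. By the Smoothing Lemma, $N$, $M$
and $M^\dagger$ map $\Gc$ into itself. Moreover, $G^n N G^{-n-2}$,
$G^n M G^{-n-1}$ and $G^n M^\dagger G^{-n-1}$ are bounded, uniformly in
$\lambda$. The operator $N$ is symmetric, and the Cauchy-Schwarz inequality
gives
\begin{equation} \label{MN}
\| M \chi \|^2 \leq \int \! dt \, k(t) \, \| a(t) \chi \|^2
= \langle \chi, N \chi \rangle \, , \quad \chi \in \Gc \, .
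\end{equation}
The essential point is that the real part of $N$ remains positive under
imaginary time translations. This leads to an estimate of the type introduced
by Combes and Thomas \cite{CoTh}, with the energy in the role of the position.
No constant depending on $a$ appears in it.

\head{Resolvent Lemma}
Let $\varepsilon > 0$ and $\varphi \in \Db$. There is a vector
$u \in D(e^{H/\lambda}) \subset \Gc$ such that
$$
(1 + \varepsilon N) \, u = \varphi \quad \mbox{and} \quad
\| e^{H/\lambda} u \| \leq \| e^{H/\lambda} \varphi \| \, .
$$

\prf{Proof}
Choose $E$ so large that $\varphi \in P_E \Hc$. On $P_E \Hc$ the positive
operators $F(t) \doteq P_E \, a(t)^\dagger a(t) \, P_E$ are bounded. Since $H$
is bounded there, $t \mapsto F(t)$ extends to an entire function which is
bounded on horizontal strips, and
$e^{H/\lambda} F(t) e^{-H/\lambda} = F(t - i/\lambda)$. The function $k$ is
holomorphic and decreases exponentially in the strip
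$|\mathrm{Im} \, t| \leq 1/\lambda$. Shifting the contour we obtain
$$
e^{H/\lambda} \, P_E N P_E \, e^{-H/\lambda}
= \int \! dt \, k(t + i/\lambda) \, F(t) \, .
$$
This operator has non-negative real part, because
$$
\mathrm{Re} \, k(t + i/\lambda) = \frac{\lambda}{\pi} \,
\frac{\cosh(\lambda t) \cos 1}{|\cosh(\lambda t + i)|^2} > 0 \, .
$$
Put $u_E \doteq (1 + \varepsilon P_E N P_E)^{-1} \varphi \in P_E \Hc$ and
$y_E \doteq e^{H/\lambda} u_E$. It follows that
$$
\| y_E \|^2 \leq \mathrm{Re} \, \langle y_E, e^{H/\lambda}
(1 + \varepsilon P_E N P_E) e^{-H/\lambda} y_E \rangle
= \mathrm{Re} \, \langle y_E, e^{H/\lambda} \varphi \rangle \, ,
$$
so $\| y_E \| \leq \| e^{H/\lambda} \varphi \|$. Let $y$ be a weak limit of
$y_E$ along some sequence $E \to \infty$, and put
$u \doteq e^{-H/\lambda} y$. Then $u$ satisfies the stated bound. For
$\psi \in \Db$ and large $E$ one has
$\langle (1 + \varepsilon N) \psi, u_E \rangle = \langle \psi, \varphi \rangle$.
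In the limit this equation holds for $u$. As $u \in \Gc$ and $N$ is symmetric
on $\Gc$, we conclude that $(1 + \varepsilon N) u = \varphi$. \eop

\prf{Proof of the Proposition}
Choose $\delta > 0$ such that the hypothesis holds for $|t| < 4\delta$. Let
$a = A_\eta$ with $\eta < \delta$, and let $0 < \varepsilon \leq 1$.

We first construct bounded approximations of $a$. By the Resolvent Lemma, the
space $(1 + \varepsilon N) \Gc$ is dense. Since $N \geq 0$, one has
$\| \chi \| \leq \| (1 + \varepsilon N) \chi \|$ for $\chi \in \Gc$. Hence
\eqref{MN} yields
$\varepsilon \| M \chi \|^2 \leq \| (1 + \varepsilon N) \chi \|^2$. So there
is a unique bounded operator $T_\lambda$ with
\begin{equation} \label{T}
T_\lambda \, (1 + \varepsilon N) \chi = M \chi \, , \quad \chi \in \Gc \, ,
\qquad \mbox{and} \qquad \| T_\lambda \| \leq \varepsilon^{-1/2} \, .
\end{equation}
For $\varphi, \psi \in \Db$ and $\chi \in \Gc$, this relation implies
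$$
T_\lambda \varphi - M \varphi = - \varepsilon \, T_\lambda N \varphi \, ,
\qquad
\langle T_\lambda^* \psi - M^\dagger \psi, (1 + \varepsilon N) \chi \rangle
= - \varepsilon \, \langle N M^\dagger \psi, \chi \rangle \, .
$$
Therefore
$\| T_\lambda \varphi - M \varphi \| \leq \varepsilon^{1/2} \| N \varphi \|$
and
$\| T_\lambda^* \psi - M^\dagger \psi \| \leq \varepsilon \| N M^\dagger \psi \|$.
The norms on the right are bounded uniformly in $\lambda$. Moreover,
$M \varphi \to a \varphi$ and $M^\dagger \psi \to a^\dagger \psi$ as
$\lambda \to \infty$. Let $T^\varepsilon$ be a limit point of $T_\lambda$ in
the weak operator topology as $\lambda \to \infty$. Then
\begin{equation} \label{approx}
\| T^\varepsilon \varphi - a \varphi \| \leq C_\varphi \, \varepsilon^{1/2} \, ,
\qquad
\| T^{\varepsilon *} \psi - a^\dagger \psi \| \leq C_\psi \, \varepsilon \, ,
\end{equation}
with constants that do not depend on $\varepsilon$.

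Next we show that $T^\varepsilon \in \fR(B)'$. Let $b$ be one of the operators
$B(s)_{\eta'}$ or $B^\dagger(s)_{\eta'}$, where $|s| < \delta$ and
$\eta' < \delta$. For $|t| < \delta$, both $a(t)$ and $a(t)^\dagger$ commute
weakly with $b$. By part (i) of the Smoothing Lemma they commute with $b$ as
operators on $\Gc$. So only the times $|t| \geq \delta$ contribute to $[b,N]$
and $[M,b]$. These times have total weight at most $2 e^{-\lambda \delta}$,
whence
\begin{equation} \label{tail}
\| [b,N] \, G^{-3} \| + \| [M,b] \, G^{-3} \| \leq C \, e^{-\lambda \delta}
\end{equation}
with $C$ independent of $\lambda$. Given $\varphi \in \Db$, let $u \in \Gc$ be
the vector provided by the Resolvent Lemma. Then
$b \varphi = (1 + \varepsilon N) b u + \varepsilon [b,N] u$. Applying
\eqref{T} to $\chi = u$ and to $\chi = bu$ we find
\begin{equation} \label{comm}
T_\lambda b \varphi - b \, T_\lambda \varphi
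= [M,b] \, u + \varepsilon \, T_\lambda [b,N] \, u \, .
\end{equation}
The function $3E^\gamma - E/\lambda$ is negative for
$E > (3\lambda)^{1/(1-\gamma)}$. Hence it is bounded above by
$3 (3\lambda)^{\gamma/(1-\gamma)}$ for all $E \geq 0$, and the Resolvent Lemma
gives
$$
\| G^3 u \| \leq \exp \big( 3 (3\lambda)^{\gamma/(1-\gamma)} \big) \,
\| e^{H} \varphi \| \, .
$$
Combining this with \eqref{T}, \eqref{tail} and \eqref{comm}, we arrive at
\begin{equation} \label{main}
\| T_\lambda b \varphi - b \, T_\lambda \varphi \| \leq
C \exp \big( 3 (3\lambda)^{\gamma/(1-\gamma)} - \lambda \delta \big) \,
\| e^{H} \varphi \| \, .
\end{equation}
Since $\gamma < 1/2$, one has $\gamma/(1-\gamma) < 1$, so the right hand side
tends to $0$ as $\lambda \to \infty$. Thus $T^\varepsilon$ commutes weakly
with $b$. The operator $T^\varepsilon$ does not depend on $b$, so we may let
$\eta' \to 0$. It follows that $T^\varepsilon$ commutes weakly with $B(s)$ and
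$B^\dagger(s)$ for $|s| < \delta$. The latter statement means that
$T^{\varepsilon *}$ commutes weakly with $B(s)$. Part (ii) of the Smoothing
Lemma now shows that $T^\varepsilon \in \fR(B)'$.

Finally, let $S \in \fR(B)$. Then
$\langle T^{\varepsilon *} \psi, S \varphi \rangle
= \langle S^* \psi, T^\varepsilon \varphi \rangle$ for
$\psi, \varphi \in \Db$. Letting $\varepsilon \to 0$ and using \eqref{approx},
we see that $S$ commutes weakly with $A_\eta$. Letting $\eta \to 0$, it
commutes weakly with $A$. For small $|s|$, the operator $A(s)$ satisfies the
hypothesis of the Proposition as well, so $S$ commutes weakly with $A(s)$.
Another application of part (ii) gives
$S \overline{A} \subset \overline{A} S$. The same holds for $S^*$, hence
$S \in \fR(A)'$. \eop

\prf{Proof of the Theorem}
Let $g$ be a smooth function on $\RR$ with compact support. The domain $\Dc$
is stable under $g(H)$, which acts on the underlying Schwartz functions by
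averaging over time translations. Given $\varphi \in P_E \Hc$, choose $g = 1$
on $[0,E]$ and vectors $\chi_n \in \Dc$ converging to $\varphi$. Then
$g(H) \chi_n \in \Dc \cap \Db$ converges to $\varphi$ in the norm
$\| G \cdot \|$. By \eqref{bound}, each $\Phi(f)$ therefore extends from
$\Dc \cap \Db$ to a tame operator which is contained in its closure. Fields
commuting on $\Dc$ give rise to weakly commuting tame operators.

The tame operator has the same closure as $\Phi(f)$. Indeed, let
$\chi \in \Dc$ and $g(0) = 1$. The test functions defining $g(H/n) \chi$
converge in Schwartz space to those defining $\chi$. So
$g(H/n) \chi \to \chi$ and $\Phi(f) g(H/n) \chi \to \Phi(f) \chi$, showing
that $\Dc \cap \Db$ is a core.

If $f_1, f_2$ have compact, spacelike separated supports, these remain
spacelike separated under small time translations of $f_1$. So the Proposition
applies to $\Phi_1(f_1)$ and $\Phi_2(f_2)$, and locality follows. Isotony and
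covariance hold by definition of the net. Let $\fR$ be the von Neumann algebra
generated by all $\fR(\Oc)$. The projection onto $\overline{\fR \Omega}$ lies
in $\fR'$, so it commutes with the closures of the smeared fields. Its range
thus contains all vectors $\Phi_1(f_1) \cdots \Phi_n(f_n) \Omega$ with
compactly supported $f_j$, and these span a dense subspace. \eop

Fermi fields are covered as well. If $\Gamma$ is the grading operator and
$Z \doteq (1 + i\Gamma)/(1+i)$, one applies the Proposition to $\Phi_1(f_1)$
and $Z \Phi_2(f_2) Z^*$ and obtains twisted locality. We also note that the
positivity condition of \cite{BoYn}, being necessary for the existence of a
local net, holds automatically if $\gamma < 1/2$.

\section{Central commutators}

The restriction $\gamma < 1/2$ in the estimate \eqref{main} might appear to be
an artifact of the method. The following example shows that it is not.

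\subsection{Linked intervals}

We use a one-dimensional version of the linked commutators of \cite{BCRV}. Let
$\Fc$ be the Bose Fock space over $L^2(\RR_+, dp)$, with vacuum $\Omega$,
creation and annihilation operators $c^*, c$ and coherent vectors
$e(\xi) \doteq e^{c^*(\xi)} \Omega$. Let $H$ be the second quantization of
$p$. Fix $\ell \doteq 1/16$ and put, for $\mathrm{Im} \, z \geq 0$,
$$
\xi_z(p) \doteq p^{-1/2} \, e^{ipz} \, (1 - e^{ip\ell}) \, .
$$
The free field $X(u) \doteq c^*(\xi_u) + c(\xi_u)$, $u \in \RR$, is a chiral
current integrated over the interval $[u, u + \ell]$. For
$\mathrm{Im} \, z < 0$, Frullani's formula gives
\begin{equation} \label{w}
\int_0^\infty \! dp \, e^{-ipz} \, \frac{2 (1 - \cos p\ell)}{p}
= \log i(z - \ell) + \log i(z + \ell) - 2 \log iz \, ,
\end{equation}
with principal values of the logarithms. At $z = u - v - i0$ this is the
two-point function of $X$. Taking its imaginary part, one finds
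\begin{equation} \label{link}
[X(u), X(v)] = \begin{cases}
- 2\pi i & \mbox{if} \ \ 0 < u - v < \ell \, , \\
\ \ 0 & \mbox{if} \ \ u - v > \ell \, .
\end{cases}
\end{equation}
So the commutator is central and stable under small translations. It is
different from $0$ exactly when the two pairs of endpoints are linked. Its
value suggests that the real exponential of $X$ is a local field. The
underlying mechanism is known in quantum mechanics, where Fuglede used it to
separate formal from strong commutation relations \cite{Fu}.

\head{Proposition}
The Wick exponential $\Theta(x) \doteq \ :\! e^{X} \!:\!(x^0 + x^1)$ is a
tempered, hermitian, local and translation covariant field on two-dimensional
Minkowski space. It satisfies the spectrum condition, has a unique vacuum and
obeys energy bounds with exponent $\gamma = 1/2$. Yet the net which it
generates is not local.

\prf{Proof}
Points at spacelike distance have different values of $u = x^0 + x^1$, so it
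suffices to work on the line. We follow the usual construction of Wick
exponentials \cite{Wi}. The exponential of \eqref{w} is the even rational
function $K(z) \doteq 1 - \ell^2/z^2$. For
$0 < \mathrm{Im} \, z_1 < \dots < \mathrm{Im} \, z_n$ put
$$
\Psi_n(z_1, \dots, z_n) \doteq \prod_{i<j} K(z_i - z_j) \
e(\xi_{z_1} + \dots + \xi_{z_n}) \, .
$$
These vectors depend holomorphically on their arguments, and
\begin{equation} \label{W}
\langle \Psi_n(z), \Psi_m(z') \rangle
= W_{n+m}(\bar z_n, \dots, \bar z_1, z'_1, \dots, z'_m) \, , \qquad
W_n(z) \doteq \prod_{i<j} K(z_i - z_j) \, .
\end{equation}
Since $|K(z)| \leq 1 + \ell^2 / |\mathrm{Im} \, z|^2$, they have tempered
boundary values $\Psi_n(g)$, where $g$ is a Schwartz function on $\RR^n$
\cite[Ch.\ 2]{StWi}. Let $\Dc$ be the span of these vectors and $\Omega$, and
let $\Hc \subset \Fc$ be its closure. By \eqref{W}, the formula
$\Theta(f) \Psi_n(g) \doteq \Psi_{n+1}(f \otimes g)$ defines a hermitian field
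on $\Dc$ whose Wightman functions are the boundary values of the $W_n$.
Covariance, the spectrum condition and the uniqueness of the vacuum are
inherited from $\Fc$. The function $(z_r - z_{r+1})^2 \, W_n(z)$ is symmetric
in $z_r, z_{r+1}$ and has no singularity in $z_r - z_{r+1}$. Its boundary
value therefore does not depend on the order of these two arguments, which
proves locality.

We turn to the energy bounds. One has
$\int_0^\infty dp \, |\xi_u(p)|^2 / p = \pi \ell$, so that
$\| c(\xi_u) \varphi \| \leq (\pi \ell)^{1/2} \| H^{1/2} \varphi \|$. Since
$c(\xi_u)$ maps $P_E \Fc$ into itself, the same is true of
$L_u \doteq e^{c(\xi_u)}$, and
$$
\| L_u P_E \| \leq e^{\sqrt{\pi \ell E}} \, .
$$
In particular, $L_u e^{-\tau H}$ and $L_u L_v e^{-\tau H}$ are bounded for
$\tau > 0$. On $\Psi_n(z)$, the operator $L_u$ acts by multiplication with
$\prod_j K(u - z_j)$. Comparison with \eqref{W} gives
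\begin{equation} \label{forms}
\langle \psi, \Theta(u) \varphi \rangle
= \langle L_u \psi, L_u \varphi \rangle \, , \qquad
\langle \psi, \Theta(u) \Theta(v) \varphi \rangle
= K(u - v - i0) \, \langle L_u L_v \psi, L_u L_v \varphi \rangle
\end{equation}
whenever $\psi, \varphi$ are of the form $\Psi_n(z)$. Keeping all imaginary
parts above $\tau > 0$ and passing to boundary values in the differences of
the $z_j$, one extends \eqref{forms} to $\psi, \varphi \in e^{-\tau H} \Dc$.
This space contains $\Dc \cap \Db$.

Let $\varphi \in \Dc \cap P_E \Hc$. On $P_E \Fc$, each derivative of
$L_u = U(u) L_0 U(-u)$ costs at most a factor $2E$ in norm. The distribution
$K(u - v - i0)$ has order at most $2$. So the second relation in \eqref{forms}
implies, for $f$ with compact support,
$$
\| \Theta(f) \varphi \| \leq C_f \, (1 + E) \, e^{2\sqrt{\pi \ell E}} \,
\| \varphi \| \, .
$$
As in the proof of the Theorem, this estimate extends by continuity to all
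$\varphi \in P_E \Hc$, with $E + 1$ in place of $E$ on the right. We have
$4\pi \ell < 1$, so summation over unit intervals of the energy yields
\eqref{bound} with $\gamma = 1/2$.

Now let $f_1, f_2 \geq 0$ be non-zero test functions with disjoint supports,
both contained in an interval of length less than $\ell$. They can be obtained
from test functions in two spacelike separated double cones by integration
over $x^0 - x^1$. The first relation in \eqref{forms} shows that
$\Theta(f_1)$ and $\Theta(f_2)$ are positive on the core $\Dc \cap \Db$. Their
Friedrichs extensions are invariant under all unitaries which leave the
respective closures invariant. So they are affiliated with $\fR(\Theta(f_1))$
and $\fR(\Theta(f_2))$. If these algebras commuted, the two extensions would
have a joint spectral measure supported in $\RR_+^2$. This would give
$\langle \Theta(f_1) \Omega, \Theta(f_2) \Omega \rangle \geq 0$. But
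$$
\langle \Theta(f_1) \Omega, \Theta(f_2) \Omega \rangle
= \int \! du \, dv \, f_1(u) f_2(v)
\Big( 1 - \frac{\ell^2}{(u-v)^2} \Big) < 0 \, ,
$$
so the net is not local. \eop

\subsection{Linked loops}

Below the threshold $\gamma = 1/2$, central commutators cannot hide in this
way. Their values on the field algebra determine the group commutators.

\head{Corollary}
Let $A, B$ be tame for some $\gamma < 1/2$ and essentially selfadjoint on
$\Db$. Suppose that there is some $\kappa \in \RR$ such that, for all
sufficiently small $|t|$,
$$
\langle A(t) \psi, B \varphi \rangle - \langle B \psi, A(t) \varphi \rangle
= i \kappa \, \langle \psi, \varphi \rangle \, , \quad \psi, \varphi \in \Db \, .
$$
Then
$e^{ir\overline{A}} e^{is\overline{B}} e^{-ir\overline{A}} e^{-is\overline{B}}
= e^{-i\kappa rs} \, 1$ for all $r, s \in \RR$.

\prf{Proof}
By \eqref{link} there are real test functions $f_1, f_2$ such that the free
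field operators $X_j \doteq X(f_j)$ satisfy $[X_1(t), X_2] = -i\kappa$ for
small $|t|$. They are bounded by multiples of $(1+H)^{1/2}$, are essentially
selfadjoint on the vectors of bounded energy and satisfy the Weyl relations.
Equip $\Hc \otimes \Fc$ with the sum of the two Hamiltonians. The operators
$A \otimes 1 + 1 \otimes X_1$ and $B \otimes 1 + 1 \otimes X_2$ are then tame,
and they commute weakly under small time translations. Their closures are the
selfadjoint generators of
$e^{ir\overline{A}} \otimes e^{ir\overline{X}_1}$ and
$e^{is\overline{B}} \otimes e^{is\overline{X}_2}$. These two groups commute by
the Proposition of Section~2. The group commutator of the second factors is
$e^{i\kappa rs}$, and the statement follows. \eop

As an application, let $F$ be a Wightman field in four dimensions which
satisfies the homogeneous Maxwell equation, has a unique vacuum and obeys
energy bounds with $\gamma < 1/2$. Let $A(g)$ be its intrinsic vector
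potential. It is defined for real, co-closed one-forms $g$ with compact
support by $A(g) \doteq F(f)$, where $f$ is any compactly supported
co-primitive of $g$. Suppose that $g_1, g_2$ have spacelike separated
supports. It is shown in \cite[Appendix]{BCRV} that $[A(g_1), A(g_2)]$ is
unchanged under small translations of either test function and under all joint
translations, and that it commutes with the field. So it maps $\Omega$ to a
multiple of itself and is equal to some number $i\kappa$ on $\Dc$.

Assume in addition that the operators $A(g)$ are essentially selfadjoint, and
put $V(r,g) \doteq \exp(ir\overline{A(g)})$. By the Corollary, the group
commutator of $V(r,g_1)$ and $V(s,g_2)$ is a scalar. If $g_1, g_2$ have
spacelike separated co-primitives, then $\kappa = 0$ and the two groups
commute. The closure of $r\overline{A(g_1)} + s\overline{A(g_2)}$ is then a
selfadjoint extension of $A(rg_1 + sg_2)$, so
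$V(r,g_1) V(s,g_2) = V(1, rg_1 + sg_2)$. Together with the group property in
$r$, these are the defining relations of the universal algebra of \cite{BCRV}.
Hence that algebra is represented in each such theory.

\section{Summary}

We have shown that Wightman fields with polynomial energy bounds generate a
local net of von Neumann algebras on their own Hilbert space, with which the
closures of the smeared fields are affiliated. The order of the bounds, the
spin of the fields and the dimension of spacetime play no role. The proof
balances two effects of an average over a time span $1/\lambda$. The averaged
field violates locality by an amount of order $e^{-\lambda \delta}$, while the
resolvent of its averaged square transfers energies of order $\lambda$ only.
The resulting error tends to zero as long as the field grows no faster than
$\exp(H^\gamma)$ with $\gamma < 1/2$. At $\gamma = 1/2$ the two effects are of
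the same size, and a central commutator of linked supports can destroy the
locality of the algebras.

Energy bounds are a hypothesis of our theorem, and we make no statement about
fields which lack them. Our counterexample is not covariant under boosts. So
it establishes the optimality of the exponent for translation covariant fields
only, and the range $1/2 \leq \gamma < 1$ remains undecided for Lorentz
covariant ones.

\section*{Appendix}

We supply here the proof of the Smoothing Lemma. The function $h$ belongs to
the Gevrey class of order $2$. So for fixed $\eta$ there is a constant $C$
such that $\| h_\eta^{(m)} \|_1 \leq C^{m+1} m^{2m}$ for all $m \geq 1$.

\head{Lemma}
If $T$ is bounded, then $G^n T_\eta G^{-n}$ is bounded for all $n \geq 0$.

\prf{Proof}
Let $Q_j$ be the spectral projection of $H$ for $[j, j+1)$, and put
$Y \doteq Q_j T_\eta Q_k$. By partial integration, the $m$-fold commutator of
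$H$ with $Y$ has norm at most $\| T \| \, \| h_\eta^{(m)} \|_1$. On operators
from $Q_k \Hc$ to $Q_j \Hc$, the commutator with $H$ differs from
multiplication by $j - k$ by a map of norm at most $1$. Hence, if
$r \doteq |j - k| - 1 > 0$,
$$
\| Y \| \leq C \, \| T \| \, (C m^2 / r)^m \, , \quad m \geq 1 \, .
$$
For large $r$ we take for $m$ the integer part of $(r/eC)^{1/2}$. This gives
$\| Y \| \leq C' \exp(-c \, |j-k|^{1/2})$ for all $j, k$, with some $c > 0$.
Since $E \mapsto E^\gamma$ is increasing and subadditive, it follows that
$$
\| Q_j \, G^n T_\eta G^{-n} Q_k \| \leq
C' \exp \big( n (|j-k| + 1)^\gamma - c \, |j-k|^{1/2} \big) \, .
$$
The blocks with a fixed value of $j - k$ form an orthogonal sum, so their sum
obeys the same bound. This bound is summable over $j - k$ because
$\gamma < 1/2$. \eop

Part (i) of the Smoothing Lemma follows by applying this result to the bounded
operators $A G^{-1}$ and $A^\dagger G^{-1}$, since
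$A_\eta = (A G^{-1})_\eta \, G$.

For part (ii), note that $T(s)$ commutes weakly with $A$ for small $|s|$.
Hence so does $T_\eta$ for small $\eta$. Let $\varphi \in \Db$. By the Lemma,
$T_\eta \varphi \in D(G) \subset D(\overline{A})$, and for $\psi \in \Db$
$$
\langle \psi, \overline{A} \, T_\eta \varphi \rangle
= \langle A^\dagger \psi, T_\eta \varphi \rangle
= \langle \psi, T_\eta A \varphi \rangle \, .
$$
So $\overline{A} \, T_\eta \varphi = T_\eta A \varphi$. As $\eta \to 0$, the
operators $T_\eta$ converge strongly to $T$. Since $\overline{A}$ is closed,
we obtain $T \varphi \in D(\overline{A})$ and
$\overline{A} \, T \varphi = T A \varphi$. As $\Db$ is a core for
$\overline{A}$, this proves $T \overline{A} \subset \overline{A} T$.

\begin{thebibliography}{99}
\small

\bibitem{BoYn} H.-J. Borchers and J. Yngvason, Positivity of Wightman
functionals and the existence of local nets, Commun. Math. Phys. {\bf 127}
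(1990) 607.

\bibitem{BoZi} H.-J. Borchers and W. Zimmermann, On the self-adjointness of
field operators, Nuovo Cim. {\bf 31} (1964) 1047.

\bibitem{Bu} D. Buchholz, On quantum fields that generate local algebras,
J. Math. Phys. {\bf 31} (1990) 1839.

\bibitem{BCRV} D. Buchholz, F. Ciolli, G. Ruzzi and E. Vasselli, The universal
C*-algebra of the electromagnetic field, Lett. Math. Phys. {\bf 106} (2016)
269, arXiv:1506.06603.

\bibitem{BuHa} D. Buchholz and R. Haag, The quest for understanding in
relativistic quantum physics, J. Math. Phys. {\bf 41} (2000) 3674,
arXiv:hep-th/9910243.

\bibitem{CaKaLoWe} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From
vertex operator algebras to conformal nets and back, Mem. Amer. Math. Soc.
{\bf 254} (2018), no. 1213.

\bibitem{CaTaWe} S. Carpi, Y. Tanimoto and M. Weiner, Local energy bounds and
strong locality in chiral CFT, Commun. Math. Phys. {\bf 390} (2022) 169.

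\bibitem{CoTh} J.M. Combes and L. Thomas, Asymptotic behaviour of
eigenfunctions for multiparticle Schr\"odinger operators, Commun. Math. Phys.
{\bf 34} (1973) 251.

\bibitem{DrFr} W. Driessler and J. Fr\"ohlich, The reconstruction of local
observable algebras from the Euclidean Green's functions of relativistic
quantum field theory, Ann. Inst. H. Poincar\'e A {\bf 27} (1977) 221.

\bibitem{DrSuWi} W. Driessler, S.J. Summers and E.H. Wichmann, On the
connection between quantum fields and von Neumann algebras of local operators,
Commun. Math. Phys. {\bf 105} (1986) 49.

\bibitem{FrHe} K. Fredenhagen and J. Hertel, Local algebras of observables and
pointlike localized fields, Commun. Math. Phys. {\bf 80} (1981) 555.

\bibitem{Fu} B. Fuglede, On the relation $PQ - QP = -iI$, Math. Scand.
{\bf 20} (1967) 79.

\bibitem{HaKa} R. Haag and D. Kastler, An algebraic approach to quantum field
theory, J. Math. Phys. {\bf 5} (1964) 848.

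\bibitem{Ne} E. Nelson, Analytic vectors, Ann. Math. {\bf 70} (1959) 572.

\bibitem{RaTaTe} C. Raymond, Y. Tanimoto and J.E. Tener, Unitary vertex
algebras and Wightman conformal field theories, Commun. Math. Phys. {\bf 395}
(2022) 299, arXiv:2203.10795.

\bibitem{StWi} R.F. Streater and A.S. Wightman, \textit{PCT, Spin and
Statistics, and All That}, Benjamin, New York 1964.

\bibitem{Wi} A.S. Wightman, Introduction to some aspects of the relativistic
dynamics of quantized fields, in: \textit{Carg\`ese Lectures in Theoretical
Physics 1964}, Gordon and Breach, New York 1967.

\end{thebibliography}

\end{document}
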